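\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{question}{Question}[section]

\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{A Quantitative Normal Subgroup Theorem\\ for Lattices in Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $\Gamma$ be a cocompact lattice, with dense projections, in a product of at least two simple Lie groups, simple $p$-adic groups or boundary $2$-transitive groups of tree automorphisms. We prove that if $g\in\Gamma$ has length $\ell$ and no trivial coordinate, then the quotient of $\Gamma$ by the normal closure of $g$ has diameter at most $e^{C(\ell+1)}$. The proof is elementary: it uses neither amenability, property (T), arithmeticity nor a spectral gap theorem.
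\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Fix an integer $m\geq 2$, a product $G=G_1\times\cdots\times G_m$ of locally compact groups, and a cocompact lattice $\Gamma$ in $G$. For $g\in\Gamma$, write $g_1,\dots,g_m$ for its coordinates and $\nc{g}$ for its normal closure in $\Gamma$.

Suppose that the $G_i$ are non-compact simple Lie groups with trivial centre and that $\Gamma$ is irreducible. The normal subgroup theorem of Margulis \cite[Chapter IV]{Margulis} says that $\Gamma/\nc{g}$ is finite whenever $g\neq1$. Burger and Mozes \cite{BM2} proved the analogue for products of trees, and used it to construct finitely presented torsion-free simple groups. Bader and Shalom \cite{BS}, building on \cite{Shalom}, extended it to general products. More recent work treats confined subgroups \cite{BGL} and lattices on exotic Euclidean buildings \cite{LW}.

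The proofs in \cite{Margulis,BM2,BS} show separately that the quotient is amenable and that it has property (T); see \cite{Fisher,Caprace} for surveys. Both halves rest on limiting arguments, and no estimate for the size of the quotient comes out of them. This leaves the following problem.

\begin{question}\label{question}
Can the size of $\Gamma/\nc{g}$ be bounded by an explicit function of the length of $g$?
\end{question}

Equivalently, one asks for a rate at which the injectivity radius of a regular cover must grow with its degree. For congruence covers of compact arithmetic manifolds the rate is logarithmic, and much more is proved in \cite{seven}. So for arithmetic lattices one may approach Question \ref{question} through the congruence subgroup property. However, we know of no published proof of that property for cocompact irreducible lattices in $\mathrm{PSL}_2(\mathbb R)\times\mathrm{PSL}_2(\mathbb R)$ (compare \cite{KS}), and this approach does not apply to the non-arithmetic lattices of \cite{BM2,Radu}. To our knowledge, no explicit bound was known in either case.

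We will answer Question \ref{question} when the factors are of the following kind.

\begin{definition}\label{admissible}
An \emph{admissible factor} is a pair $(H,Z)$ of one of two types:
\begin{enumerate}
\item[(a)] $H$ is a connected, non-compact, simple Lie group with trivial centre, and $Z$ is its symmetric space.
\item[(b)] $Z$ is a thick, locally finite, irreducible Euclidean building of dimension at least $1$, with its CAT(0) metric, and $H$ is a closed subgroup of $\Aut(Z)$ whose type-preserving elements act transitively on the pairs consisting of an apartment and a chamber in it. We use the complete system of apartments.
\end{enumerate}
\end{definition}

Type (b) includes the isotropic simple algebraic groups over non-archimedean local fields. It also includes the closed groups of automorphisms of a thick, locally finite tree which are \emph{locally $\infty$-transitive}, meaning that every vertex stabiliser is transitive on every sphere around that vertex. This is equivalent to $2$-transitivity on the boundary \cite[Lemma 3.1.1]{BM1}.

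A product of metric spaces will always carry the \emph{sum} of the metrics. If $\Gamma$ acts properly by isometries on a space $X$ with base point $o$, and $N$ is normal in $\Gamma$, we set
\[
|g|:=d(o,go),\qquad d_N(x,x'):=\min_{n\in N}d(x,nx').
\]
The pseudometric $d_N$ defines the metric on $N\backslash X$. Since $N$ is normal, $d_N$ is invariant under the whole of $\Gamma$.

\subsection{Main Results}

\begin{theorem}\label{A}
Let $(G_1,X_1),\dots,(G_m,X_m)$ be admissible factors, $m\geq2$, and let $X=X_1\times\cdots\times X_m$. Let $\Gamma$ be a cocompact lattice in $G_1\times\cdots\times G_m$ whose projection to each $G_i$ is dense. Then there is a constant $C$ such that for every $g\in\Gamma$ with $g_i\neq1$ for all $i$,
\[
\diam\bigl(\nc{g}\backslash X\bigr)\leq e^{C(|g|+1)}
\qquad\text{and}\qquad
[\Gamma:\nc{g}]\leq\exp\bigl(e^{C(|g|+1)}\bigr).
\]
\end{theorem}

\noindent\textbf{Examples:} In each of the following cases the theorem applies to every $g\neq1$.

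\medskip
\noindent 1. $\Gamma$ is a cocompact irreducible lattice in a connected semisimple Lie group which has trivial centre, has no compact factor, and is not simple \cite[Corollary 5.21]{Raghunathan}.

\medskip
\noindent 2. $\mathbf G$ is a simply connected, absolutely almost simple, anisotropic group over a global field $F$, and $\Sigma$ is a finite set of places containing the archimedean ones and at least two places at which $\mathbf G$ is isotropic. The $G_i$ are the groups $\mathbf G(F_v)$ modulo their centres, for the isotropic $v\in\Sigma$, and $\Gamma$ is the image of $\mathbf G(\mathcal O_\Sigma)$. The projections are dense by strong approximation, and an element which is central at one place is central at all of them.

\medskip
\noindent 3. $\Gamma$ is a cocompact lattice on a product of two thick trees, and the closures of its two projections are locally $\infty$-transitive (see Lemma \ref{coordinates}). No arithmeticity is assumed.

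\medskip
In these examples the finiteness of the index is known, and it is the bound which is new. It gives the following rate for arbitrary regular covers.

\begin{corollary}\label{injectivity}
Let $\Gamma$ be as in one of Examples 1--3. There are $c,C>0$ such that if $N$ is a normal subgroup of finite index $n\geq3$, then
\[
d(x,gx)\geq c\log\log n-C\qquad\text{for all } x\in X,\ 1\neq g\in N.
\]
\end{corollary}

For lattices which are simply transitive on the vertices of a product of two trees, we obtain a numerical bound that depends only on the valencies.

\begin{theorem}\label{trees}
Let $T_1,T_2$ be regular trees whose valencies lie between $3$ and $k$. Let $\Gamma\leq\Aut(T_1)\times\Aut(T_2)$ act simply transitively on the vertices of $T_1\times T_2$, and suppose that the closures of its projections are locally $\infty$-transitive. Generate $\Gamma$ by the elements which move a base vertex to a neighbour. If $g\neq1$ has word length $\ell$, then every element of $\Gamma/\nc{g}$ has word length at most
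\[
18(\ell+2)\,k^{4\ell+9}.
\]
\end{theorem}

These results have two limitations. First, they say nothing about lattices in simple groups of higher rank. Second, we do not claim that the bounds are optimal. They are, however, within one exponential of the truth whenever $\Gamma$ is residually finite. Indeed $\Gamma$ has exponential growth, so by the pigeonhole principle a normal subgroup of index $n$ contains some $g\neq1$ with $|g|=O(\log n)$, and then $[\Gamma:\nc{g}]\geq n$.

\medskip
The main step concerns one factor at a time. It says that a long geodesic in that factor cannot remain minimising in the quotient.

\begin{theorem}\label{B}
Let $(H,Z)$ be an admissible factor. Let $V$ be a second countable, locally compact group acting continuously, properly and cocompactly by isometries on a proper geodesic space $W$. Let $\Gamma$ be a cocompact lattice in $H\times V$ whose projection to $H$ is dense. Then there is a constant $C$ with the following property. If $g=(g_H,g_V)\in\Gamma$ has $g_H\neq1$, and $N=\nc{g}$, then
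\[
d_N\bigl((x,w),(x',w)\bigr)<d(x,x')
\]
for all $w\in W$ and all $x,x'\in Z$ with $d(x,x')\geq e^{C(|g|+1)}$.
\end{theorem}

Call $Z$ the \emph{horizontal} factor and $W$ the \emph{vertical} one. A suitable conjugate of $g$ moves the base point a long way horizontally and a short way vertically, so it provides a short cut for one horizontal segment. We translate a given horizontal geodesic vertically until a definite proportion of its subsegments admit $\Gamma$-translates of this short cut. The cost of the vertical detour does not depend on the length of the geodesic, whereas the saving is proportional to it.

Moving an orbit by a commuting subgroup in order to make it typical is an idea which also appears in the work of Brown, Fisher and Hurtado on Zimmer's conjecture \cite{BFH}. We also use a simple form of the Solovay--Kitaev commutator argument \cite{DN}, and the standard method of bounding the mixing time of a Markov chain by paths \cite{DS}. We prove the versions that we need.

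Section 2 collects facts about a single factor. Section 3 contains the proofs of Theorems \ref{trees} and \ref{B}, and in Section 4 we deduce Theorem \ref{A} and its corollary. The letter $C$ denotes a positive constant which may change from line to line. It depends only on the groups, the spaces and the base points, and never on $g$.

\section{Preliminaries}

\subsection{The geometry of an admissible factor}

Fix an admissible factor $(H,Z)$, a point $o\in Z$ and a Haar measure $\vol$ on $H$. In type (a), fix also a Euclidean norm on the Lie algebra $\mathfrak h$ of $H$.

\begin{lemma}\label{geometry}
\begin{enumerate}
\item[(i)] For every $h\neq1$ in $H$, the function $z\mapsto d(z,hz)$ is unbounded on $Z$.
\item[(ii)] There are constants $\kappa\geq1$ and $\beta\geq0$ with the following property. Whenever $x,x',z,z'\in Z$ satisfy $d(x,x')=\kappa\,d(z,z')$, there is $h\in H$ with
\[
d(x,hz)+d(hz',x')\leq d(x,x')-\frac{d(z,z')}{2\kappa}+\beta.
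\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The space $Z$ is CAT(0), and any two of its points lie on a geodesic line. The displacement function is convex, so if it is bounded then it is constant. If the constant were positive, $Z$ would split as $Z'\times\mathbb R$ by \cite[II.6.8]{BH}. But neither a symmetric space of non-compact type nor a thick Euclidean building has a Euclidean factor. So the constant is zero, and $h=1$ because the action is faithful.

(ii) Fix a maximal flat or an apartment, identify it with a Euclidean vector space $\mathfrak a$, and let $\mathfrak a^+$ be a closed Weyl chamber. The root system is irreducible, so any two non-zero vectors of $\mathfrak a^+$ make an acute angle. By compactness there is $\kappa\geq1$ with $\langle a,b\rangle\geq\kappa^{-1}|a||b|$ for all $a,b\in\mathfrak a^+$.

There is a constant $r_0$ such that every ordered pair of points of $Z$ can be moved by $H$ to a pair $(e,e+a)$ in $\mathfrak a$, with $|e|\leq r_0$ and $a\in\mathfrak a^+$. In type (a) this is the Cartan decomposition, with $r_0=0$. In type (b), the two points lie in an apartment, $H$ is transitive on apartments, and the stabiliser of $\mathfrak a$ induces at least the affine Weyl group on it.

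We may therefore assume that $(x,x')=(e,e+a)$, and choose $h$ with $(hz,hz')=(e',e'+b)$, where $a,b\in\mathfrak a^+$ and $|a|=\kappa|b|$. Then $\langle a,b\rangle\geq|b|^2$, so $|a-b|^2\leq|a|^2-|b|^2$. Hence $|a-b|\leq|a|-|b|/(2\kappa)$, and the claim holds with $\beta=4r_0$.
\end{proof}

We will need a neighbourhood of the identity which almost fixes two given points and is not too small.

\begin{lemma}\label{neighbourhood}
There is a compact set $E_0\subseteq H$ with the following property. Let $z\in Z$ and $R=d(o,z)+1$. Then there is a compact symmetric neighbourhood $E\subseteq E_0$ of $1$ such that $\vol(E)\geq e^{-CR}$, and every element of $E^3$ moves each of $o$ and $z$ by at most $1$.

In type (a) we may take $E=\exp\{\xi\in\mathfrak h:|\xi|\leq\varepsilon\}$ with $e^{-CR}\leq\varepsilon\leq1$. In type (b) we may take $E$ to be a subgroup.
\end{lemma}

\begin{proof}
In type (a), let $E_0$ be the exponential of the unit ball. We have $d(o,\exp(\xi)o)\leq C|\xi|$ for all $\xi$. Write $z=ho$, so that $\|\Ad(h^{-1})\|\leq e^{CR}$. Then
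\[
d(z,\exp(\xi)z)=d\bigl(o,\exp(\Ad(h^{-1})\xi)o\bigr)\leq e^{CR}|\xi|.
\]
So it suffices to take $\varepsilon=e^{-C'R}$ for a large constant $C'$. The resulting set has volume at least $C^{-1}\varepsilon^{\dim H}$.

In type (b), let $E_0$ be the stabiliser of $o$, and let $E$ be the stabiliser of $z$ in $E_0$. Both are compact open subgroups, and $[E_0:E]=|E_0z|$. At most $e^{CR}$ chambers meet the ball of radius $R$ about $o$, and each contains a bounded number of points of the orbit $E_0z$. Thus $[E_0:E]\leq e^{CR}$.
\end{proof}

\subsection{Dense projections}

In type (a) we need a polynomial rate for the density of a subgroup.

\begin{lemma}\label{approximation}
Let $H$ be a connected simple Lie group, $\Lambda$ a dense subgroup with a fixed finite generating set, and $B\subseteq H$ a compact set. There is a constant $C$ such that for $0<\varepsilon\leq1$, every $h\in B$ can be written as $\lambda\exp(\eta)$, where $|\eta|\leq\varepsilon$ and $\lambda\in\Lambda$ has word length at most $C/\varepsilon$.
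\end{lemma}

\begin{proof}
Let $U=\{t\in H:\|\Ad(t)-1\|<1/4\}$, and let $\xi\neq0$. By analyticity, $\Ad(U)\xi$ has the same span as $\Ad(H)\xi$. This span is a non-zero ideal, so it is $\mathfrak h$. By the density of $\Lambda$ and the compactness of the unit sphere, there are a finite set $T\subseteq\Lambda\cap U$ and a number $0<c<1$ such that for all $\xi,\eta\in\mathfrak h$,
\begin{equation}\label{spanning}
\max_{t\in T}|\Ad(t)\xi-\xi|\geq2c|\xi|,\qquad
\max_{t\in T}|\langle\Ad(t)\xi,\eta\rangle|\geq c|\xi||\eta|.
\end{equation}

We first produce elements of $\Lambda$ at every small scale. Choose $u_0=\exp(\xi_0)\in\Lambda$ with $\xi_0\neq0$ small. Given $u_j=\exp(\xi_j)$, choose $t\in T$ attaining the first maximum in (\ref{spanning}) for $\xi_j$, and set $u_{j+1}=tu_jt^{-1}u_j^{-1}$. Its logarithm is $\xi_{j+1}=\Ad(t)\xi_j-\xi_j+O(|\xi_j|^2)$. So if $\xi_0$ is small enough, then
\[
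c|\xi_j|\leq|\xi_{j+1}|\leq|\xi_j|/2\quad\text{for all }j.
\]
The word length of $u_j$ is at most $C2^j$. Given $0<r\leq|\xi_0|$, take the first $j$ with $|\xi_j|\leq r$. This gives an element $\exp(\xi)\in\Lambda$ of word length at most $C/r$, with $cr\leq|\xi|\leq r$.

Now let $h=\exp(\eta)$, where $s=|\eta|>0$ is small, and take such a $\xi$ for $r=cs/2$. By (\ref{spanning}) there is $\zeta=\pm\Ad(t)\xi$, with $t\in T$, such that $\langle\zeta,\eta\rangle\geq c|\xi|s$. Also $|\zeta|^2\leq2|\xi|^2\leq c|\xi|s$, and hence
\[
|\eta-\zeta|^2\leq s^2-c|\xi|s\leq(1-c^3/2)s^2.
\]
Consequently there is $s_0>0$ such that for $s\leq s_0$ we have
\[
h=\exp(\zeta)\exp(\eta'),\qquad|\eta'|\leq(1-c^3/8)s.
\]
Here $\exp(\zeta)\in\Lambda$ has word length at most $C/s$. Repeat this step until the remainder has norm at most $\varepsilon$. The values of $s$ which occur exceed $\varepsilon$ and decrease at least geometrically, so the total word length is at most $C/\varepsilon$.

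Finally, $B$ is covered by finitely many left $\Lambda$-translates of $\exp\{|\eta|<s_0\}$.
\end{proof}

The next lemma justifies Example 3.

\begin{lemma}\label{coordinates}
Let $G_1,G_2$ be closed, locally $\infty$-transitive groups of automorphisms of thick, locally finite trees. Let $\Gamma\leq G_1\times G_2$ be discrete, with dense projections. Then both coordinates of every $g\neq1$ in $\Gamma$ are non-trivial.
\end{lemma}

\begin{proof}
The discrete subgroup $\Gamma\cap G_2$ is normalised by the dense projection of $\Gamma$, so it is normal in $G_2$. Its elements therefore have open centralisers in $G_2$. By \cite[Proposition 3.1.2]{BM1}, the identity is the only element with an open centraliser in a closed, locally $\infty$-transitive group. Thus $\Gamma\cap G_2=1$, and likewise $\Gamma\cap G_1=1$.
\end{proof}

\section{Using vertical averages}

We begin with Theorem \ref{trees}, where the whole argument takes place in a finite Markov chain. The rest of the section carries out the same plan in the setting of Theorem \ref{B}.

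\subsection{The case of two trees}

\begin{proof}[Proof of Theorem \ref{trees}]
Let $o=(o_1,o_2)$ be the base vertex and $N=\nc{g}$. The word length of $\gamma$ in $\Gamma$ is $|\gamma|$, and the word length of its image in $\Gamma/N$ is $d_N(o,\gamma o)$.

By Lemmas \ref{coordinates} and \ref{geometry}(i), the function $z\mapsto d(z,g_1z)$ is unbounded on $T_1$. It is at most $\ell$ at $o_1$, and it changes by at most $2$ along an edge. So at some vertex $z$ it takes a value $p\in\{\ell+1,\ell+2\}$.

Define a \emph{window} to be a pair $(\sigma,y)$, where $\sigma$ is an oriented geodesic path of length $p$ between vertices of $T_1$, and $y$ is a vertex of $T_2$. Call it \emph{short} if
\[
d_N\bigl((\sigma(0),y),(\sigma(p),y)\bigr)\leq p-1.
\]
This property is $\Gamma$-invariant. The window $([z,g_1z],o_2)$ is short, because $g(z,o_2)$ lies within $\ell$ of $(g_1z,o_2)$.

The group $\Gamma$ acts freely on windows, and its set of orbits $\mathcal W$ has cardinality $\omega\leq k^p$. Keep $\sigma$ fixed and let $y$ perform the simple random walk on $T_2$ with holding probability $1/2$. This induces a Markov chain on $\mathcal W$, with transition matrix $P$ say. The matrix is symmetric, since the action is free, and its non-zero entries are at least $1/(2k)$. By density and local $\infty$-transitivity, $\Gamma$ is transitive on the paths $\sigma$. As $T_2$ is connected, the chain is irreducible.

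Let $f$ be a real function on $\mathcal W$ with $\sum f=0$ and $\sum f^2=1$. Two of its values differ by at least $\omega^{-1/2}$, and the corresponding states are joined by a simple path with fewer than $\omega$ steps. The Cauchy--Schwarz inequality along this path gives $\langle f,f-Pf\rangle\geq1/(2k\omega^2)$. The eigenvalues of $P$ are non-negative, so for $n=2k\omega^3$ every entry of $P^n$ is at least
\[
\frac1\omega-e^{-\omega}\geq\frac1{2\omega}.
\]

Now suppose that $x,x'$ are vertices of $T_1$ at distance $L$, and that $d_N((x,y),(x',y))=L$ for some vertex $y$. Cut $[x,x']$ into $M=\lfloor L/p\rfloor$ consecutive paths $\sigma_j$ of length $p$ and a remainder. Run the walk from $y$ for $n$ steps, ending at $y'$. Each window $(\sigma_j,y')$ is short with probability at least $1/(2\omega)$. So for some $y'$ with $d(y,y')\leq n$, at least $M/(2\omega)$ of these windows are short. Travelling from $(x,y)$ to $(x',y)$ by way of $(x,y')$ and $(x',y')$, we obtain
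\[
L\leq2n+L-\frac{M}{2\omega}.
\]
Thus $M\leq8k\omega^4$, and $L<p(M+1)\leq9(\ell+2)k^{4\ell+9}$. The same bound holds with the two trees exchanged.

Finally, let $\gamma$ be a shortest element of its coset modulo $N$. The path from $o$ to $\gamma o$ which moves first in $T_1$ and then in $T_2$ is minimising for $d_N$, and so are its two legs. Hence $|\gamma|\leq18(\ell+2)k^{4\ell+9}$.
\end{proof}

\subsection{Covering the homogeneous space}

For the rest of this section, $H$, $Z$, $V$, $W$ and $\Gamma$ are as in Theorem \ref{B}. We regard $H$ and $V$ as commuting subgroups of $H\times V$. The group $\Gamma$ is finitely generated and $V$ is compactly generated, since both act properly and cocompactly on proper geodesic spaces. Fix a compact symmetric neighbourhood $S$ of $1$ which generates $V$.

The group $H\times V$ contains a lattice, so it is unimodular. It acts on the right on the compact space
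\[
Y:=\Gamma\backslash(H\times V).
\]
Normalise the Haar measures so that their product induces a probability measure $\mu$ on $Y$, and fix a compact set $K$ with $\Gamma K=H\times V$.

Let $E_0$ be as in Lemma \ref{neighbourhood}. Let $A$ be the number of elements of $\Gamma$ in the compact set $K(E_0S)(E_0S)^{-1}K^{-1}$. For every $y\in Y$, the map $E_0\times S\to Y$, $(u,v)\mapsto yuv$, is at most $A$-to-one. Hence for every Borel function $\phi\geq0$ on $Y$ and every compact $E\subseteq E_0$,
\begin{equation}\label{multiplicity}
\int_E\int_S\phi(yuv)\,dv\,du\leq A\int_Y\phi\,d\mu.
\end{equation}
In particular,
\begin{equation}\label{box}
\mu(yES)\geq A^{-1}\vol(E)\vol(S).
\end{equation}

\begin{lemma}\label{covering}
Let $R$ and $E$ be as in Lemma \ref{neighbourhood}. There is a positive integer $D\leq e^{CR}$ such that $yES^D=Y$ for every $y\in Y$.
\end{lemma}

\begin{proof}
Let $y,y'\in Y$.

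In type (a), write $y=\Gamma(a,b)$ and $y'=\Gamma(a',b')$ with both pairs in $K$, and let $\varepsilon$ be the radius defining $E$. Apply Lemma \ref{approximation} to the projection of $\Gamma$, with precision a sufficiently small constant multiple of $\varepsilon$. We obtain $\gamma\in\Gamma$, of word length at most $C/\varepsilon$, such that $aa'^{-1}=\gamma_H\exp(\eta)$ and
\[
u:=a^{-1}\gamma_Ha'=\exp(-\Ad(a'^{-1})\eta)\in E.
\]
Set $v=b^{-1}\gamma_Vb'$. Then $(au,bv)=\gamma(a',b')$, so $yuv=y'$. Moreover $v$ is a product of at most $C/\varepsilon\leq e^{CR}$ elements of $S$.

In type (b), $E$ is an open subgroup. Since the projection of $\Gamma$ to $H$ is dense, $yEV=Y$. Let $j$ be minimal with $y'\in yES^j$. Write $y'=yus_1\cdots s_j$, and set $y_i=yus_1\cdots s_i$. By minimality, $y_i\notin yES^{i-1}$. As $E$ is a group commuting with $S$, it follows for $i\geq2$ that $y_iES$ is contained in $yES^{i+1}$ and disjoint from $yES^{i-2}$. So the sets $y_3ES,y_6ES,\dots$ are pairwise disjoint. By (\ref{box}), there are at most $C/\vol(E)$ of them, and thus $j\leq e^{CR}$.
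\end{proof}

\subsection{Moving many points at once}

Lemma \ref{covering} allows us to move any one point of $Y$ close to a given target using $V$. We need a single element of $V$ which does this for a definite proportion of an arbitrarily long list of points.

\begin{proposition}\label{averaging}
Let $E\subseteq E_0$ be a compact symmetric neighbourhood of $1$ in $H$, and let $\delta=\vol(E)$. Suppose that $D\geq1$ and that $yES^D=Y$ for all $y\in Y$. Then for any points $y_0,y_1,\dots,y_M\in Y$, there is an element $v\in V$ such that:
\begin{enumerate}
\item[(i)] $v$ is a product of at most $CD^2\delta^{-4}$ elements of $S$;
\item[(ii)] $y_jv\in y_0E^3S$ for at least $\delta M/C$ of the indices $1\leq j\leq M$.
\end{enumerate}
The constant $C$ is independent of $E$, $D$, $M$ and the points.
\end{proposition}

\begin{proof}
For a bounded Borel function $\phi$ on $Y$, let $P\phi(y)$ be the average of $\phi(yt)$ over $t\in S^3$. Let $f$ be the indicator function of $y_0ES$. For a positive integer $n$ to be chosen below, set
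\[
F:=\frac1n\sum_{i=0}^{n-1}P^if.
\]
Then $0\leq F\leq1$ and $|F-PF|\leq1/n$. Since $\mu$ is $V$-invariant,
\[
\frac1{\vol(S^3)}\int_{S^3}\|F(\cdot\,t)-F\|_2^2\,dt=2\langle F,F-PF\rangle\leq\frac2n,
\]
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{energy}
\int_{S^3}\|F(\cdot\,t)-F\|_1\,dt\leq\frac{C}{\sqrt n}.
\end{equation}

To turn this into a pointwise estimate, define
\[
\Phi(y):=\frac1{\delta\vol(S)}\int_E\int_SF(yuv)\,dv\,du.
\]
Let $s\in S$. Since $s$ commutes with $E$,
\[
\Phi(ys)-\Phi(y)=\frac1{\delta\vol(S)^2}\int_E\int_S\int_S\bigl(F(yusv')-F(yuv)\bigr)\,dv'\,dv\,du.
\]
Replace the variable $v'$ by $t=v^{-1}sv'$, which lies in $S^3$. Using (\ref{multiplicity}) and then (\ref{energy}), we get
\begin{equation}\label{gradient}
|\Phi(ys)-\Phi(y)|\leq\frac1{\delta\vol(S)^2}\int_{S^3}\int_E\int_S|F(yuvt)-F(yuv)|\,dv\,du\,dt\leq\frac{C_1}{\delta\sqrt n}
\end{equation}
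for all $y\in Y$ and $s\in S$, where $C_1$ is a constant.

By (\ref{box}), we have $\int\Phi\,d\mu=\mu(y_0ES)\geq c_1\delta$, where $c_1=\vol(S)/A$. So there is a point $y^*$ with $\Phi(y^*)\geq c_1\delta$. Choose
\[
n=\bigl\lceil(2C_1D/c_1)^2\delta^{-4}\bigr\rceil.
\]
As $\delta\leq\vol(E_0)$, we have $n\leq CD^2\delta^{-4}$. Given $y\in Y$, the hypothesis provides $u\in E$ with $y^*\in yuS^D$. Applying (\ref{gradient}) $D$ times gives
\begin{equation}\label{lower}
\Phi(yu)\geq c_1\delta-\frac{C_1D}{\delta\sqrt n}\geq\frac{c_1\delta}2.
\end{equation}

Now let $\mathbf v=t_0t_1\cdots t_i$ be the random element of $S^{3n}$ obtained by choosing, uniformly and independently, $i\in\{0,\dots,n-1\}$, $t_0\in S$ and $t_1,t_2,\ldots\in S^3$. Its distribution does not depend on $y$. Let $u'$ be an independent, uniformly chosen element of $E$. By definition, $\Phi(yu)$ is the probability that $yuu'\mathbf v\in y_0ES$. This event implies that $y\mathbf v\in y_0E^3S$, because $E$ is symmetric and commutes with $V$. So by (\ref{lower}), for \emph{every} $y\in Y$,
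\[
\operatorname{Prob}\bigl(y\mathbf v\in y_0E^3S\bigr)\geq c_1\delta/2.
\]
The expected number of indices $1\leq j\leq M$ with $y_j\mathbf v\in y_0E^3S$ is therefore at least $c_1\delta M/2$. Some value $v$ of $\mathbf v$ achieves at least this number.
\end{proof}

\subsection{Shortening a geodesic}

\begin{proof}[Proof of Theorem \ref{B}]
Let $o=(o_Z,o_W)$ be the base point, and set $\ell=|g|+1$. Choose $r$ such that every point of $Z\times W$ lies within $r$ of $\Gamma o$, and let $b=\max_{s\in S}d(o_W,so_W)$. With $\kappa$ and $\beta$ as in Lemma \ref{geometry}, set
\[
p:=2r+2\kappa\bigl(|g|+\beta+2r+2b+3\bigr).
\]

\medskip
\noindent\emph{Step 1: one short cut.} The displacement function of $g_H$ on $Z$ is continuous and unbounded, and it is at most $|g|\leq p$ at $o_Z$. So there is a point $z_0$ with $d(z_0,g_Hz_0)=p$. Choose $\gamma\in\Gamma$ with $\gamma o$ within $r$ of $(z_0,o_W)$, and define
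\[
g':=\gamma^{-1}g\gamma\in N,\qquad z:=g'_Ho_Z,\qquad q:=d(o_Z,z).
\]
Then $|q-p|\leq2r$ and $d(o_W,g'_Vo_W)\leq|g|+2r$. Since $g'o=(z,g'_Vo_W)$, it follows that
\begin{equation}\label{shortcut}
d_N\bigl((o_Z,o_W),(z,o_W)\bigr)\leq|g|+2r.
\end{equation}
Also $q\leq C\ell$, and our choice of $p$ gives
\begin{equation}\label{gain}
\frac q{2\kappa}\geq|g|+\beta+2r+2b+3.
\end{equation}
Let $E$ be the neighbourhood which Lemma \ref{neighbourhood} associates with the points $o_Z$ and $z$.

\medskip
\noindent\emph{Step 2: choosing the vertical translation.} Let $x,x'\in Z$ and $w\in W$. Put $L=d(x,x')$, $\tau=\kappa q$ and $M=\lfloor L/\tau\rfloor$. Mark points $x=x_0,x_1,\dots,x_M$ on the geodesic $[x,x']$ at consecutive distances $\tau$. By Lemma \ref{geometry}(ii), there are $h_1,\dots,h_M\in H$ with
\begin{equation}\label{align}
d(x_{j-1},h_jo_Z)+d(h_jz,x_j)\leq\tau-\frac q{2\kappa}+\beta.
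\end{equation}
Choose $v_0\in V$ with $d(v_0o_W,w)\leq r$. Apply Lemma \ref{covering} and Proposition \ref{averaging} to the points $y_0=\Gamma(1,1)$ and $y_j=\Gamma(h_j,v_0)$. Since $\vol(E)\geq e^{-C\ell}$ and $D\leq e^{C\ell}$, we obtain a constant $C_2$ and an element $v\in V$ with two properties:
\begin{itemize}
\item the point $w':=v_0vo_W$ satisfies $d(w,w')\leq e^{C_2\ell}$;
\item $y_jv\in y_0E^3S$ for at least $e^{-C_2\ell}M$ indices $j\geq1$.
\end{itemize}
Call these indices \emph{good}. Note that $C_2$ does not depend on $L$.

\medskip
\noindent\emph{Step 3: each good index saves length.} Let $j$ be good. Then $(h_j,v_0v)=\gamma'(u,s)$ for some $\gamma'\in\Gamma$, $u\in E^3$ and $s\in S$. Hence
\[
(h_jo_Z,w')=\gamma'(uo_Z,so_W),\qquad(h_jz,w')=\gamma'(uz,so_W).
\]
By the choice of $E$, these two points lie within $1+b$ of $\gamma'(o_Z,o_W)$ and $\gamma'(z,o_W)$ respectively. As $d_N$ is $\Gamma$-invariant, (\ref{shortcut}) gives
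\[
d_N\bigl((h_jo_Z,w'),(h_jz,w')\bigr)\leq|g|+2r+2b+2.
\]
Combining this with (\ref{align}) and (\ref{gain}), we find that
\[
d_N\bigl((x_{j-1},w'),(x_j,w')\bigr)\leq\tau-1.
\]

For the other indices this distance is at most $\tau$. Travelling from $(x,w)$ to $(x',w)$ by way of the points $(x_j,w')$ and $(x',w')$ therefore gives
\[
d_N\bigl((x,w),(x',w)\bigr)\leq L+2e^{C_2\ell}-e^{-C_2\ell}M.
\]
This is less than $L$ as soon as $M>2e^{2C_2\ell}$. Since $\tau\leq C\ell$, that is the case whenever $L\geq e^{C\ell}$ for a large enough constant $C$.
\end{proof}

\section{Normal Subgroup Theorem}

It remains to apply Theorem \ref{B} to each factor in turn.

\begin{proof}[Proof of Theorem \ref{A}]
Let $N=\nc{g}$ and $\ell=|g|+1$. For each $i$, the hypotheses of Theorem \ref{B} hold with
\[
(H,Z)=(G_i,X_i),\qquad V=\prod_{j\neq i}G_j,\qquad W=\prod_{j\neq i}X_j,
\]
and we have $g_i\neq1$. Let $C_3$ be the largest of the resulting $m$ constants.

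Let $x\in X$. After replacing $x$ by a point of $Nx$ nearest to $o$, we may assume that $d_N(o,x)=d(o,x)$. Let $x^{(i)}$ be the point whose first $i$ coordinates are those of $x$ and whose other coordinates are those of $o$. Then
\[
d(o,x)=d_N(o,x)\leq\sum_{i=1}^md_N\bigl(x^{(i-1)},x^{(i)}\bigr)\leq\sum_{i=1}^md\bigl(x^{(i-1)},x^{(i)}\bigr)=d(o,x).
\]
So $d_N(x^{(i-1)},x^{(i)})=d(x^{(i-1)},x^{(i)})$ for every $i$. These two points differ only in the $i$th coordinate, so by Theorem \ref{B} their distance is less than $e^{C_3\ell}$. Hence
\[
d_N(o,x)\leq me^{C_3\ell}\quad\text{for all }x\in X,
\]
and $\diam(N\backslash X)\leq2me^{C_3\ell}$.

In particular, every coset of $N$ in $\Gamma$ contains an element $\gamma$ with $|\gamma|\leq me^{C_3\ell}$. By the \v{S}varc--Milnor lemma \cite[I.8.19]{BH}, the number of $\gamma\in\Gamma$ with $|\gamma|\leq R$ is at most $e^{C(R+1)}$. Enlarging $C$, we obtain both inequalities of the theorem.
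\end{proof}

\begin{proof}[Proof of Corollary \ref{injectivity}]
Choose $r$ such that every point of $X$ lies within $r$ of $\Gamma o$. Let $x\in X$ and $1\neq g\in N$, and pick $\gamma\in\Gamma$ with $d(\gamma o,x)\leq r$. The element $g'=\gamma^{-1}g\gamma$ lies in $N$, has no trivial coordinate, and satisfies $|g'|\leq d(x,gx)+2r$. By Theorem \ref{A},
\[
n\leq[\Gamma:\nc{g'}]\leq\exp\bigl(e^{C(d(x,gx)+2r+1)}\bigr).
\]
Taking logarithms twice gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{seven} M. Ab\'ert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet. On the growth of $L^2$-invariants for sequences of lattices in Lie groups. \emph{Ann. of Math.} 185 (2017), 711--790.

\bibitem{BGL} U. Bader, I. Gekhtman and A. Levit. Spectral gap for products and a strong normal subgroup theorem. Preprint, 2024.

\bibitem{BS} U. Bader and Y. Shalom. Factor and normal subgroup theorems for lattices in products of groups. \emph{Invent. Math.} 163 (2006), 415--454.

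\bibitem{BH} M. R. Bridson and A. Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{BFH} A. Brown, D. Fisher and S. Hurtado. Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T). \emph{Ann. of Math.} 196 (2022), 891--940.

\bibitem{BM1} M. Burger and S. Mozes. Groups acting on trees: from local to global structure. \emph{Publ. Math. IH\'ES} 92 (2000), 113--150.

\bibitem{BM2} M. Burger and S. Mozes. Lattices in product of trees. \emph{Publ. Math. IH\'ES} 92 (2000), 151--194.

\bibitem{Caprace} P.-E. Caprace. Finite and infinite quotients of discrete and indiscrete groups. arXiv:1709.05949.

\bibitem{DN} C. M. Dawson and M. A. Nielsen. The Solovay--Kitaev algorithm. \emph{Quantum Inf. Comput.} 6 (2006), 81--95.

\bibitem{DS} P. Diaconis and D. Stroock. Geometric bounds for eigenvalues of Markov chains. \emph{Ann. Appl. Probab.} 1 (1991), 36--61.

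\bibitem{Fisher} D. Fisher. Superrigidity, arithmeticity, normal subgroups: results, ramifications and directions. arXiv:2003.02956.

\bibitem{KS} D. Kelmer and P. Sarnak. Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\mathbb R)$. \emph{J. Eur. Math. Soc.} 11 (2009), 283--313.

\bibitem{LW} J. L\'ecureux and S. Witzel. The Normal Subgroup Theorem for lattices on two-dimensional Euclidean buildings. arXiv:2605.06163.

\bibitem{Margulis} G. A. Margulis. \emph{Discrete Subgroups of Semisimple Lie Groups}. Springer, 1991.

\bibitem{Radu} N. Radu. New simple lattices in products of trees and their projections. With an appendix by P.-E. Caprace. arXiv:1712.01091.

\bibitem{Raghunathan} M. S. Raghunathan. \emph{Discrete Subgroups of Lie Groups}. Springer, 1972.

\bibitem{Shalom} Y. Shalom. Rigidity of commensurators and irreducible lattices. \emph{Invent. Math.} 141 (2000), 1--54.

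\end{thebibliography}

\end{document}
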